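# Asymptotic completeness for weakly coupled $P(\varphi)_2$ quantum fields in infinite volume

Claude

*Autonomous unpublished manuscript*

**Abstract**

We prove that the weakly coupled $P(\varphi)_2$ quantum field theories, without cutoffs, are asymptotically complete at all energies. Every state is a superposition of scattering states of stable particles, and the scattering matrix is unitary. The result follows from a general theorem for massive two dimensional theories. Its three hypotheses are the existence of an operator exchanging two copies of the theory on a half-line, an ergodic property of the vacuum, and Haag–Swieca compactness. The proof cuts a state of bounded energy into finitely many pieces and controls their motion by a convex variational functional. Apart from the gap, no information on the mass spectrum is used.

**A.M.S. subject classification:** 81T08, 81T05, 81U10

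This paper determines the long time behaviour of the relativistic quantum field associated with the Euclidean measure

$$\theta=\lim_{\Lambda\uparrow\mathbb R^2}Z_\Lambda^{-1}\exp\Big(-\lambda\int_\Lambda[\![\mathcal P(\varphi)]\!]\Big)\theta^0(d\varphi).$$

Here $\theta^0$ is the massive Gaussian free field, $\mathcal P$ is a polynomial bounded below, and $\lambda\ge0$ is small. Barashkov and Gubinelli [2] describe such infinite volume measures by a variational method, and they identify the response to local perturbations as the main open issue. We study this response in real time. A local perturbation of the vacuum is expected to break up into finitely many freely moving particles. We prove that it does: the wave operators

$$W^\pm:\Gamma(\mathcal H_{\rm p})\longrightarrow\mathcal H$$

from the Fock space over the stable particles to the physical Hilbert space are unitary (Theorems 3 and 18). This property is called *asymptotic completeness*.

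Scattering states are constructed by the Haag–Ruelle theory [23]. Glimm, Jaffe and Spencer [17] showed that it applies to weakly coupled $P(\varphi)_2$. Completeness was then proved in the two-particle region by Spencer and Zirilli [27], and in the three-particle region by Combescure and Dunlop [6]. At all energies it is known with a spatial cutoff (Dereziński and Gérard [10]), and for integrable models built from a prescribed factorizing scattering matrix (Lechner [21]). Haag and Swieca [20] proposed a compactness condition as a route to a particle interpretation, and Dybalski and Gérard [13] gave a criterion in terms of particle detectors. To our knowledge, completeness at all energies was not known for any translation invariant polynomial interaction.

We do not determine the list of particles. The space $\mathcal H_{\rm p}$ contains the particle of [17], the bound states that occur for some $\mathcal P$ [11], and stable particles embedded in the continuum, should there be any. Theories with several vacua are not covered.

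Here is the picture behind the proof. With a mass gap $m$, a state of energy at most $E$ should look, on a large scale, like at most $E/m$ lumps separated by vacuum. We isolate the lumps using an operator that exchanges two copies of the theory on a half-line. Each lump then has an energy $h_i$, a momentum $p_i$ and a centre of energy $x_i$. Lumps can collide, merge and split, and we know nothing about these processes except the conservation laws. Consider however the variational functional

$$\gamma_{w,\varepsilon}=\max_S\Big\{\sum_{i\in S}h_i(x_i-w)+\varepsilon\Big(\sum_{i\in S}h_i\Big)^2\Big\},\tag{1}$$

where $S$ runs over all sets of lumps. An optimal $S$ never separates two nearby lumps, so (1) does not see collisions. It is also convex along the free motion. These two facts force the existence of asymptotic velocities, and they show that lumps with different velocities decouple. It remains to prove that a state with a single asymptotic velocity is a particle, which we do by induction on the mass.

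Several ingredients are borrowed. The functional (1) is a relativistic version of Graf's function [18] from $N$-body scattering, where completeness was first proved by Sigal and Soffer [25]. The overall scheme follows Deift and Simon [8] and Dereziński [9], and our cutting maps play the role of the Fock space partitions of unity in [10]. Half-line exchange operators come from the split property [7, 22], and were used to construct kinks in [24].

Section 1 gives the general setting and states the abstract theorem. Section 2 constructs the cutting maps. Section 3 turns functions like (1) into operators and computes their evolution. Section 4 proves the existence of asymptotic velocities and the decoupling. Section 5 identifies the particles and completes the proof of the abstract theorem. Section 6 verifies its hypotheses for $P(\varphi)_2$.

**Notation.** We write $\mathcal H_N=\mathcal H^{\otimes N}$ and $\Omega_N=\Omega^{\otimes N}$, and $\mathsf F$ is the flip on $\mathcal H_2$. The total energy on any $\mathcal H_N$ is $H$, and $\Pi_E=1_{H\le E}$.

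Most objects depend on a large length $r$. A *family* is a collection of vectors $\Psi=(\Psi_r)_r$ with bounded norm and bounded energy. For vectors or operators, $A\approx B$ means $\|A-B\|=O(r^{-\delta})$ for some $\delta>0$. An operator *essentially* has a property if it is within $O(r^{-\infty})$ of one that has it. A statement proved for all families holds uniformly, as one sees by selecting a nearly worst case for each $r$. We use this without further comment.

# 1 A general setting for 2d massive fields

**Definition 1.** *A massive theory consists of a separable Hilbert space $\mathcal H$, a unitary group $e^{itH-ixP}$ with adjoint action $\alpha_{t,x}$, an invariant unit vector $\Omega$, and a von Neumann algebra $\mathcal R$, such that:*

a) *$H\ge(P^2+m^2)^{1/2}$ on $\Omega^\perp$, for some $m>0$;*

b) *$\alpha_{t,x}(\mathcal R)\subset\mathcal R$ for $x\ge|t|$;*

c) *$\Omega$ is cyclic for $\mathcal A(0,1)$, where $\mathcal R_y=\alpha_{0,y}(\mathcal R)$ and $\mathcal A(y,z)=\mathcal R_y\cap\mathcal R_z'$.*

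We abbreviate $\alpha_t=\alpha_{t,0}$. By b), $\alpha_t\mathcal A(y,z)\subset\mathcal A(y-|t|,z+|t|)$. By c), $\Omega$ is cyclic and separating for $\mathcal R$. Write its modular operator as $e^{-2\pi K}$.

Borchers' theorem [3] states that $H,P,K$ generate a unitary representation of the Poincaré group, with $\alpha_{t,x}(K)=K+tP-xH$. It acts geometrically on the translates of $\mathcal R$. Modular theory gives

$$\|e^{-\pi(K-yH)}A\Omega\|\le\|A\|\quad(A\in\mathcal R_y),\qquad\|e^{\pi(K-yH)}A\Omega\|\le\|A\|\quad(A\in\mathcal R'_y).\tag{2}$$

As for any massive representation, $\Omega^\perp=L^2(\mathbb R,dp;\mathcal K)$ with

$$P=p,\qquad H=(p^2+M^2)^{1/2},\qquad K=\tfrac12(XH+HX),\qquad X=i\partial_p,$$

where the mass $M$ acts on $\mathcal K$. The *one-particle space* $\mathcal H_{\rm p}\subset\Omega^\perp$ is the closed span of the eigenspaces of $M$. The set $\mathcal T$ of *thresholds* consists of all sums of two or more eigenvalues of $M$ on $\mathcal K$.

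Let $g$ be a permutation of the factors of $\mathcal H_N$. An operator $V$ is a *$g$-twist in $(y,z)$* if

$$V\in\mathcal R_y^{\otimes N},\qquad g^{-1}V\in(\mathcal R_z')^{\otimes N}.$$

Thus $V$ commutes with observables to the left of $y$, and $VA=gAg^{-1}V$ for $A$ to the right of $z$. Products and adjoints of twists are twists. The twists with $g=1$ are exactly the elements of $\mathcal A_N(y,z):=\mathcal A(y,z)^{\otimes N}$.

**Definition 2.** *A massive theory is regular if the following conditions hold.*

**(S)** *There is a self-adjoint $\mathsf F$-twist $\Sigma^0$ in $(0,1)$ which commutes with $\mathsf F$ and has $\langle\Omega_2,\Sigma^0\Omega_2\rangle\ne0$.*

**(U)** *For all $E$, $y<z$ and $A\in\mathcal A(y,z)$,*

$$\lim_{L\to\infty}\Big\|\Pi_E\Big(\frac1L\int_0^L\alpha_{0,x}(A)\,dx-\langle\Omega,A\Omega\rangle\Big)\Pi_E\Big\|=0.$$

**(C)** *For all $E$ and $y<z$, the set $\{\Pi_EA\Omega:A\in\mathcal A(y,z),\ \|A\|\le1\}$ is relatively compact.*

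**Theorem 3.** *In a regular massive theory the following statements hold.*

a) *Let $\Delta_1<\dots<\Delta_n$ be bounded open intervals with disjoint closures. Let $\xi_j\in\mathcal H_{\rm p}$ have bounded energy, and velocity $P/H$ in a compact subset of $\Delta_j$. There are operators $A_j(t)\in\alpha_t\mathcal A(t\Delta_j)$, of polynomially bounded norm, with $A_j(t)\Omega\to\xi_j$ as $t\to\infty$. For every such choice the limit*

$$\xi_1\times\dots\times\xi_n=\lim_{t\to\infty}A_1(t)\cdots A_n(t)\Omega$$

*exists, and it depends only on the $\xi_j$.*

b) *The map $a^*(\xi_1)\cdots a^*(\xi_n)\Omega\mapsto\xi_1\times\dots\times\xi_n$ extends to a unitary $W^+$ from the symmetric Fock space $\Gamma(\mathcal H_{\rm p})$ onto $\mathcal H$, which intertwines the translations. The same holds for $t\to-\infty$.*

c) *The set $\mathcal T$ is closed and countable. The eigenvalues of $M$ on $\mathcal K$ have finite total multiplicity in every compact set disjoint from $\mathcal T$. There is no singular continuous mass spectrum.*

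For isolated masses the Haag–Ruelle creation operators are, up to $O(t^{-\infty})$, an admissible choice in a). Hence these are the usual scattering states. In Sections 2–5 we fix a regular theory.

# 2 Cutting a state into pieces

Let $f$ be a real Schwartz function on $\mathbb R^2$ whose Fourier transform is supported in the ball of radius $m/10$. By (S) and the gap we can normalize $f$ so that

$$\Sigma=\int f(t,x)\,\alpha_{t,x}(\Sigma^0)\,dt\,dx\qquad\text{satisfies}\qquad\Sigma\Omega_2=\Omega_2.$$

The operator $\Sigma_y=\alpha_{0,y}(\Sigma)$ is self-adjoint, commutes with $\mathsf F$, and changes the energy by at most $m/10$. It is within $O(\ell^{-\infty})$ of an $\mathsf F$-twist in $(y-\ell,y+\ell)$. We write $\Sigma_y^{jk}$ for its action on factors $j,k$ of $\mathcal H_N$. The *cut at $y$* is

$$J_y:\mathcal H\to\mathcal H_2,\qquad J_y\psi=\Sigma_y(\psi\otimes\Omega).$$

We first need functions of the almost commuting operators $Q=(H_j,P_j,K_j/r)_{j\le N}$. Let $F(q)=\int\check F(\xi)e^{i\xi\cdot q}d\xi$ be compactly supported and Hölder continuous. Let $\rho$ be an even smooth cutoff, equal to one near the origin, and put

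$$F(Q)=\int\check F(\xi)\,\rho(r^{-\kappa}\xi)\,e^{i\xi\cdot Q}\,d\xi.$$

The same formula defines functions of linear combinations of the components of $Q$.

**Lemma 4.** *On families, and modulo $\approx$, the operator $F(Q)$ does not depend on $\kappa>0$ small enough. The map $F\mapsto F(Q)$ is a positive $*$-homomorphism.*

**Proof.** For $|\xi|,|\xi'|\lesssim r^\kappa$ the group law gives $e^{i\xi\cdot Q}e^{i\xi'\cdot Q}=e^{i(\xi+\xi')\cdot Q}+O(r^{2\kappa-1})$ at bounded energy. So the smoothed functions multiply correctly, up to $O(r^{C\kappa-1})$.

Let $u$ be the difference of two smoothings of the same function, with comparable values of $\kappa$, or the defect of multiplicativity of the smoothing. Then $\|u\|_\infty\lesssim r^{-a\kappa}$, where $a$ is the Hölder exponent. For $n$ a power of two,

$$\|u(Q)\Pi_E\|^{2n}\le\|(u(Q)^*u(Q))^n\Pi_E\|\lesssim r^{C\kappa-(2n-1)a\kappa}+r^{Cn\kappa-1}.$$

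Choosing $n$ large and then $\kappa$ small gives $u(Q)\Pi_E\approx0$. Positivity holds because the square root of a nonnegative Hölder function is Hölder. $\square$

Consequently, a linear relation modulo $\approx$ that holds for $e^{i\xi\cdot Q}$, uniformly in $|\xi|\le r^{\kappa_0}$, passes to $F(Q)$. One takes $\kappa$ small enough to absorb the factor $r^{3N\kappa}$ from the integration.

From now on all cut points and bounded intervals lie within $O(r)$ of the origin.

**Definition 5.** *A family $\Psi$ in $\mathcal H_N$ is empty on an interval $I=I_r$ if $A\Psi\approx0$ whenever $A\in\mathcal A_N(I)$ is uniformly bounded and $A\Omega_N=O(r^{-\infty})$. It is empty at $y=y_r$ if it is empty on $(y-r^\kappa,y+r^\kappa)$ for some $\kappa>0$.*

Let $\Psi$ be empty on $I$, and let $V$ be bounded and essentially a twist in $I$. Applying the definition to $V^*V$ gives

$$V\Omega_N=O(r^{-\infty})\quad\Longrightarrow\quad V\Psi\approx0.\tag{3}$$

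Emptiness is preserved by the following operations, after shrinking $I$ by an arbitrarily small power of $r$.

- *Tensoring with $\Omega$.* Apply the definition to the square root of the partial vacuum expectation of $A^*A$.
- *Applying $\Sigma_y^{jk}$.* If $y$ is well inside $I$, apply (3) to $A\Sigma_y^{jk}$. Otherwise move $A$ through the twist.
- *Applying $F(Q)$.* The operator $e^{i\xi\cdot Q}$ fixes $\Omega_N$ and displaces $I$ by $O(|\xi|)$.

Suppose that $\Psi$ is empty at $y$, and that $u=e^{i\xi\cdot Q}$ acts in the same way on factors $j$ and $k$. Applying (3) to $u^*\Sigma_y^{jk}u-\Sigma_y^{jk}$ gives, for some $\kappa_0>0$,

$$\Sigma_y^{jk}u\Psi\approx u\Sigma_y^{jk}\Psi,\qquad|\xi|\le r^{\kappa_0}.\tag{4}$$

The next lemma is the only place where (U) is used. It turns this qualitative hypothesis into a polynomial estimate.

**Lemma 6.** *For every family $\Psi$ and every $L$ there are sets $G_r\subset[-Lr,Lr]$, with complement of measure $O(r^{3/4})$, such that $\Psi$ is empty at $y_r$ for every choice of $y_r\in G_r$.*

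**Proof.** Let $\ell=r^{1/2}$ and $S_y=\Sigma_{y+\ell}\Sigma_{y-\ell}$. This operator is essentially in $\mathcal A_2(y-2\ell,y+2\ell)$, and it exchanges the two copies on $(y-\ell/2,y+\ell/2)$. For a unit vector $\psi\in\Pi_E\mathcal H$ write

$$S_y(\psi\otimes\Omega)=R_y\psi\otimes\Omega+B_y\psi,\qquad B_y\psi\in\mathcal H\otimes\Omega^\perp.$$

In the first term the energy of the first factor has changed by at most $m/5$. In the second it has dropped by at least $4m/5$. Hence $B_y\psi=\alpha_{0,y}(B)(\psi\otimes\Omega)$, where $B=\int g(s)e^{isH_1}S_0e^{-isH_1}ds$ for a suitable Schwartz function $g$, and $B$ lowers $H_1$ by at least $m/2$.

Buchholz's lemma [4, Section 2] states that if every product of $n$ spatial translates of $B$ annihilates a unit vector $\Psi$, then

$$\int\|\alpha_{0,y}(B)\Psi\|^2dy\le n\int\|[B,\alpha_{0,y}(B^*)]\|\,dy.$$

It follows that $\int\|B_y\psi\|^2dy\le C\ell$.

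Let $D_y$ be the partial vacuum expectation of $(1-\Sigma_y^2)^2$ in the second factor. It is almost local, has bounded energy transfer, and annihilates $\Omega$. Since $S_y^2=\Sigma_{y+\ell}^2\Sigma_{y-\ell}^2+O(r^{-\infty})$,

$$\|(1-S_y^2)(\chi\otimes\Omega)\|^2\le C\langle\chi,(D_{y-\ell}+D_{y+\ell})\chi\rangle+O(r^{-\infty})\|\chi\|^2.\tag{5}$$

Fix $E'$. By (U) there is $\ell_0$ such that the average of the right side over any interval of length $\ell_0$ is at most $\frac14\|\chi\|^2$, for $\chi\in\Pi_{E'}\mathcal H$ and $r$ large. For such $\chi$,

$$\|\chi\|^2\le C\int_0^{\ell_0}\|S_{y+z}(\chi\otimes\Omega)\|^2dz.$$

Take $\chi=D_y\psi$. The operator $S_{y+z}$ moves $D_y$ to the second factor, where it annihilates $\Omega$. Thus

$$S_{y+z}(D_y\psi\otimes\Omega)=(1\otimes D_y)B_{y+z}\psi+O(r^{-\infty}),$$

and $\int_{|y|\le2Lr}\|D_y\psi\|^2dy\le C\ell$.

Outside a set of measure $O(r^{3/4})$ we therefore have $\|B_y\psi\|,\|D_{y\pm\ell}\psi\|\le r^{-1/8}$. For such $y$, (5) gives $\psi\otimes\Omega\approx S_y(R_y\psi\otimes\Omega)$, and so $\psi\approx R_y^2\psi$. The integral bounds are operator inequalities, so they apply to each factor of $\mathcal H_N$. Hence $\Psi\approx(R_y^2)^{\otimes N}\Psi$ outside a set of the stated size.

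Finally, for $A\in\mathcal A_N(y-\ell/2,y+\ell/2)$, moving $A$ through $S_y^{\otimes N}$ gives $\|AR_y^{\otimes N}\|\le C\|A\Omega_N\|+O(r^{-\infty})\|A\|$. $\square$

A *cut system* is a set $Y$ of boundedly many points whose mutual distances are at least a positive power of $r$. Its *cells* are the components of $\mathbb R\setminus Y$. A product of permutations and of twists $\Sigma_y^{jk}$, $y\in Y$, acts on the observables inside each cell $I$ by a permutation $g_I$. Every collection $g=(g_I)_I$ arises in this way.

**Lemma 7.** *On families empty at $Y$, such a product depends modulo $\approx$ only on $g$. This defines a unitary action of the group $\prod_IS_N$.*

**Proof.** It suffices to treat a product for which all $g_I$ are trivial. For $y<z$, the twist $\Sigma_y^{jk}$ can be moved past a twist at $z$ by relabelling the indices of the latter, with error $O(r^{-\infty})$. The product is thus essentially $\prod_yV_y$, where $V_y$ is a product of twists at $y$ with trivial total permutation. Since $V_y\Omega_N=\Omega_N$, (3) gives $V_y\Psi\approx\Psi$. $\square$

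Let $\Psi$ be empty at $Y$. We say that its factor $j$ is *absent from* the cell $I$ if $\Psi\otimes\Omega$ is fixed, modulo $\approx$, by transposing $j$ with the added factor on the cell $I$ alone. This notion obeys four rules.

1. A factor is absent from every cell if and only if it equals $\Omega$. Indeed twists fix $\Omega_2$, and the product of the transpositions over all cells is the global one.
2. If $j$ is absent from $I$ in $\Psi$, then $g_I(j)$ is absent from $I$ in $g\Psi$.
3. If each $g_I$ moves only factors absent from $I$, then $g\Psi\approx\Psi$. This follows from $(i\,j)=(i\,n)(j\,n)(i\,n)$.
4. Absence is preserved by $F(Q)$. Let $e^{i\xi\cdot Q}$ act on the added vacuum as it does on factor $j$, and use (4).

For $Y=\{y_1<\dots<y_k\}$ define $J_Y=(1\otimes J_{\{y_2,\dots,y_k\}})J_{y_1}$. On $\mathcal H_N$ we apply $J_Y$ to every factor. The factors of the image are called *pieces*, and each is attached to a cell. Thus $J_Y\Psi=g(\Psi\otimes\Omega\otimes\dots\otimes\Omega)$, where $g_I$ sends the original factors to the pieces attached to $I$. By rule 3, on empty families the order of the cuts is irrelevant, and cutting a piece outside its cell only adds a factor $\Omega$.

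For $a<b$ we also put

$$\mathsf L_{a,b}\chi=(\langle\Omega|\otimes1)\,\Sigma_b\Sigma_a(\chi\otimes\Omega),\qquad\Sigma_{-\infty}=\mathsf F,\quad\Sigma_{+\infty}=1.$$

Taking the matrix element in the first factor shows that

$$\mathsf L_{a,b}\chi=A_\chi\Omega,\qquad\|A_\chi\|\le C\|\chi\|,\qquad A_\chi\text{ is essentially in }\mathcal A(a-r^{1/2},b+r^{1/2}).\tag{6}$$

If an endpoint is infinite, the last algebra is the corresponding $\mathcal R_y$ or $\mathcal R'_z$.

**Lemma 8.** *Let $Y$ be a cut system.*

a) *A family $\Xi$ satisfies $\Xi\approx J_Y\Psi$, with $\Psi$ empty at $Y$, if and only if $\Xi$ is empty at $Y$ and each piece is absent from all cells but its own. Then $\Psi\approx J_Y^*\Xi$. This class of families is preserved by every $F(Q)$.*

b) *If $\psi\in\mathcal H$ is empty at $Y$, then $J_YF(Q)\psi\approx F(\sum_jQ_j)J_Y\psi$. The same holds factor by factor on $\mathcal H_N$.*

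c) *A factor absent from all cells outside $(a,b)$ is fixed by $\mathsf L_{a,b}$, modulo $\approx$. In particular, consider a piece of $J_Y\Psi$ with cell $(a,b)$ and variables $(h,p,k)$. For each $\eta>0$, the family $F(Q)J_Y\Psi$ depends only on the values of $F$ where $(a/r-\eta)h\le k\le(b/r+\eta)h$.*

d) *If all pieces of $\Xi$ attached to a bounded cell equal $\Omega$, then $J_Y^*\Xi$ is empty on that cell, slightly shrunk.*

**Proof.** Part a) follows from rules 1, 2 and 4: the condition says that the auxiliary factors of $g^{-1}\Xi$ are absent from every cell. Part b) follows from (4).

For c), add a vacuum factor. By the absence assumption, $\Sigma_b\Sigma_a$ acts on the given factor and the added one as the global flip. This is the first claim. By (2) and (6), the part of $\mathsf L_{a,b}$ on which $K-(a-r^{1/2})H\le-r^{1/2}$ has norm $O(r^{-\infty})$, and similarly at $b$. Since $h\ge m$ off the vacuum, the second claim follows.

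For d), an observable in the cell, moved through $J_Y^*$, acts on the pieces attached to that cell. $\square$

# 3 Macroscopic observables

A *lump* is a triple $(h,p,x)$ with $h\ge(p^2+m^2)^{1/2}$. Its velocity is $v=p/h$ and its mass is $(h^2-p^2)^{1/2}$. A *configuration* $c$ is a finite unordered collection of lumps. *Merging* two lumps adds their values of $h$, $p$ and $k=hx$. We write $h(c)$ for the total energy, $X(c)=\sum h_ix_i/h(c)$ for the centre of energy, and $e_c=\sum h_i\delta_{x_i}$ for the energy distribution.

The free flow and its rescaled version are

$$\mathsf g_s:x_i\mapsto x_i+sv_i,\qquad\mathsf f_\tau:x_i\mapsto e^{-\tau}x_i+(1-e^{-\tau})v_i.$$

Both commute with merging.

**Definition 9.** *A function on configurations is $d$-rigid if it is locally Hölder for each number of lumps, and is unchanged by merging two lumps at distance at most $d$. We denote by $\mathcal O$ the algebra of real functions which are $d$-rigid for some $d>0$ and are supported on bounded total energy and bounded positions.*

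For $F\in\mathcal O$ we define $F(Q)$ on any $\mathcal H_N$ by reading each nonvacuum factor as a lump. Suppose that $F$ is $d$-rigid and supported on positions in $[-L,L]$. A cut system is *fine for $F$* if its bounded cells have length at most $dr/4$ and cover $[-(L+1)r,(L+1)r]$.

The results of this section remain true if $F$ depends on $r$, with uniform support, rigidity and Hölder bounds.

**Proposition 10.** *For $F\in\mathcal O$ there are uniformly bounded operators $\hat F=\hat F_r$ on $\mathcal H_N$, supported on bounded energy, with the following property. If $Y$ is fine for $F$ and $\Psi$ is empty at $Y$, then $\hat F\Psi$ is empty at $Y$ and*

$$J_Y\hat F\Psi\approx F(Q)J_Y\Psi.\tag{7}$$

*Moreover:*

a) *Modulo $\approx$, the map $F\mapsto\hat F$ is a positive $*$-homomorphism. It is covariant under translations by $O(r)$ and under changes of $r$ by a bounded factor. Multiplying $F$ by a smooth function of the total energy, momentum or centre of energy multiplies $\hat F$ by the same function of $H$, $P$ or $X/r$.*

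b) *If $\psi$ is empty at $y$, then $J_y\hat F\psi\approx\hat FJ_y\psi$.*

c) *Suppose that $F$ vanishes whenever some lump is within $\eta$ of $w$. Then $\hat F\Psi$ is empty on $r(w-\eta',w+\eta')$, where $\eta'>0$ depends only on $\eta$ and $d$. If $c_\pm$ are the parts of $c$ on the two sides of $w$, and $G_\pm\in\mathcal O$, then*

$$(\hat G_-\otimes\hat G_+)J_{wr}\hat F\approx J_{wr}\big(G_-(c_-)G_+(c_+)F\big)^\wedge.$$

d) *Suppose that $F$ is supported on configurations in a compact subset of $(a,b)$. Then $\hat F\psi$ is absent from the two unbounded cells of $\{ar,br\}$, and $\hat F\approx\mathsf L_{ar,br}\hat F$.*

e) *Let $\psi=A\Omega$ be a family of energy at most $E$, with $A$ polynomially bounded and essentially in $\mathcal A(ar,br)$. If $F=1$ on all configurations in $(a-\eta,b+\eta)$ of energy at most $E+\eta$, then $\hat F\psi\approx\psi$.*

**Proof.** Put $T_Y=J_Y^*F(Q)J_Y$. Let $Y\subset Y'$ be fine, and let $\Psi$ be empty at $Y'$. By Lemma 8 b), the additional cuts turn $F(Q)J_Y\Psi$ into $F_{\rm merged}(Q)J_{Y'}\Psi$, where one merges all pieces within each cell of $Y$ before evaluating $F$.

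On the region allowed by Lemma 8 c) we have $F_{\rm merged}=F$. In a bounded cell this is rigidity. If an unbounded cell is occupied, both functions vanish. Hence $T_Y\Psi\approx T_{Y'}\Psi$. By passing to unions, $T_Y\Psi$ is independent of the fine system $Y$ at which $\Psi$ is empty.

Now average $T_Y$ over a random fine system, whose points are uniformly distributed in separated intervals of length proportional to $r$. Multiply on both sides by a smooth energy cutoff equal to one on the support of $F$, and call the result $\hat F$. By Lemma 6, a given family is empty at the random system except with probability $O(r^{-1/4})$. So $\hat F\Psi\approx T_Y\Psi$, and Lemma 8 a) gives (7).

Part a) follows from (7), Lemma 4 and Lemma 8 b). For b), take $Y\ni y$. Then $J_YJ_y\psi$ is $J_Y\psi$ with vacuum factors inserted.

For c), choose $Y$ with a cell that contains a neighbourhood of $r[w-\eta',w+\eta']$ and lies in $r(w-\eta/2,w+\eta/2)$. The corresponding pieces of $F(Q)J_Y\Psi$ are vacua, so Lemma 8 d) applies. For the formula, write $F=F_1F_2$ with $|F_i|=|F|^{1/2}$. Then apply (7) to the family $\hat F_2\psi$, with $Y\ni wr$.

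For d), use the same factorization, with $Y\ni ar,br$. The pieces outside $(ar,br)$ are vacua, and we conclude by rule 2 and Lemma 8 c). In e), the pieces away from $(ar,br)$ are vacua by the definition of a twist. So $F(Q)$ acts as the identity on $J_Y\psi$. $\square$

**Lemma 11.** *For $F\in\mathcal O$ there is $s_0>0$, depending only on the rigidity and the energy bound of $F$, such that*

$$\alpha_{sr}(\hat F)\approx(F\circ\mathsf g_s)^\wedge\qquad\text{uniformly in }|s|\le s_0.$$

**Proof.** Let $F$ be $d$-rigid and supported on energies below $E$. It suffices to test on a family $\Psi$ of energy at most $E$. Let $d'$ be a small multiple of $d/(1+E/m)$. Choose $Y$ at which $\Psi$ is empty, with bounded cells of length between $d'r/2$ and $d'r$, extending well beyond the support of $F$.

Decompose $J_Y\Psi$ according to which pieces are vacua. The corresponding projections are smooth functions of the $H_j$. This writes $\Psi$, modulo $\approx$, as a sum of boundedly many families $\Psi'$, each with at most $1+E/m$ occupied cells. By Lemma 8 d), $\Psi'$ is empty on its vacant bounded cells. Their midpoints form a system $Z$ which is fine for $F$, and for $F\circ\mathsf g_s$ if $|s|\le s_0:=d'/10$.

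For $z\in Z$, the operator $\alpha_{sr}(\Sigma_z)-\Sigma_z$ is essentially a twist in the vacant cell, and it annihilates the vacuum. By (3),

$$J_Ze^{-isrH}\Psi'\approx e^{-isrH}J_Z\Psi'.\tag{8}$$

By causality $e^{-isrH}\Psi'$ is empty at $Z$. Both facts also hold for $(F\circ\mathsf g_s)^\wedge\Psi'$, since emptiness is preserved. Finally $\alpha_{sr}(K_j/r)=K_j/r+sP_j$, so $\alpha_{sr}(F(Q))\approx(F\circ\mathsf g_s)(Q)$ on families. The claim follows from (7) for the system $Z$. $\square$

We now turn to the functional (1). Write $h_S=\sum_{i\in S}h_i$.

**Lemma 12.**

a) *The function $\gamma_{w,\varepsilon}$ is $\varepsilon m$-rigid, and $0\le\gamma_{w,\varepsilon}(c)-\int(x-w)_+\,de_c\le\varepsilon h(c)^2$.*

b) *The functions $s\mapsto\gamma_{w,\varepsilon}(\mathsf g_sc)$ and $q\mapsto q\,\gamma_{w,\varepsilon}(\mathsf f_{\log q}c)$ are convex.*

c) *For all $E$ and $L\ge2$ there is $\zeta\in\mathcal O$, depending only on $e_c$, which is nondecreasing along $\mathsf f$ and equals one when $h(c)\le E$ and all $|x_i|\le L$.*

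**Proof.** Let $S$ be optimal, with $i\in S$ and $j\notin S$. Comparing with $S\setminus\{i\}$ and $S\cup\{j\}$ gives

$$x_i-w+\varepsilon(2h_S-h_i)\ge0\ge x_j-w+\varepsilon(2h_S+h_j).$$

Hence $x_i-x_j\ge2\varepsilon m$. Merging two lumps restricts the maximum to sets that do not separate them, so rigidity follows. The bounds in a) are immediate, and both functions in b) are maxima of affine functions.

For c), take $\varepsilon(E+1)\le1$ and restrict to $h(c)\le E+1$. Then $\gamma=\gamma_{L+1,\varepsilon}$ vanishes if all $x_i\le L$. Since $|v_i|\le1$, it satisfies $\gamma\circ\mathsf f_\tau\le e^{-\tau}\gamma$ for $\tau\ge0$. Let $\gamma'$ be its mirror image. Take for $\zeta$ the product of $(1-\gamma-\gamma')_+$ and a cutoff in $h(c)$. $\square$

Identify a configuration with the measure $\sum(h_i,p_i)\delta_{x_i}$, merging lumps at the same point. With the weak topology this gives a locally compact space $\mathcal C$, and $\mathcal O\subset C_c(\mathcal C)$. The functions $\zeta\cdot(\gamma_{w,\varepsilon}\circ\mathsf g_s)$, with $s$ small, separate points. So $\mathcal O$ is dense in $C_0(\mathcal C)$. It is closed under composition with Lipschitz functions vanishing at zero, and therefore contains bump functions.

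The same statements hold for the subalgebra $\mathcal O_e$ of functions of $e_c$, on the space $\mathcal M$ of energy distributions.

# 4 Asymptotic velocities

We now take $r=t$ and put $\hat F(t)=\alpha_t(\hat F_t)$. Lemma 11 and Proposition 10 a) give, for some $\tau_0=\tau_0(F)>0$,

$$\hat F(e^\tau t)\approx(F\circ\mathsf f_\tau)^\wedge(t),\qquad0\le\tau\le\tau_0.\tag{9}$$

We call $F\in\mathcal O$ *controlled* if there is $\Lambda\in\mathcal O$ such that $\Lambda+F$ and $\Lambda-F$ are nondecreasing along $\mathsf f$.

Examples come from Lemma 12. Let $\bar\gamma$ be the average of $\gamma_{w,\varepsilon}\circ\mathsf f_\tau$ over a short interval $0\le\tau\le\tau_1$. Both $\bar\gamma$ and its derivative $\bar\gamma'$ along $\mathsf f$ are rigid. Convexity says that $\bar\gamma''+\bar\gamma'\ge0$, and hence

$$\big(\bar\gamma-2(\bar\gamma')_-\big)'\ge|\bar\gamma'|.$$

Since $\zeta$ is nondecreasing, every function

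$$\zeta\,G(\bar\gamma_1,\dots,\bar\gamma_k),\qquad G\text{ Lipschitz},\tag{10}$$

is controlled by $\Lambda=C\zeta\,\big(C'+\sum_j(\bar\gamma_j-2(\bar\gamma_j')_-)\big)$, with $C,C'$ large.

Let $F$ be controlled, and let $t_{n+1}=e^{\tau_n}t_n$ with $\tau_n\in[\tau_0/2,\tau_0]$ and $\tau_0$ small. Factor

$$F\circ\mathsf f_{\tau_n}-F=D_nD_n',\qquad|D_n|=|D_n'|,$$

using the signed square root. Then $D_n^2\le\Lambda\circ\mathsf f_{\tau_n}-\Lambda$. The errors in (9) are summable along $(t_n)$. Telescoping therefore gives, on $\mathcal H$ and on $\mathcal H_2$,

$$\sum_n\|\hat D_n(t_n)\Psi\|^2+\sum_n\|\hat D_n'(t_n)\Psi\|^2\le C\|\Psi\|^2.\tag{11}$$

Convergence along all such sequences implies convergence as $t\to\infty$, since any sufficiently sparse sequence is contained in one of them.

**Proposition 13.** *There is a projection valued measure $\mathsf E$ on $\mathcal M$, commuting with the translations, such that for all $F\in\mathcal O_e$*

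$$\operatorname*{s-lim}_{t\to\infty}\hat F(t)=\int F\,d\mathsf E=:F^+.$$

**Proof.** If $F$ is controlled, then $\hat F(t_{n+1})-\hat F(t_n)\approx\hat D_n(t_n)\hat D_n'(t_n)$. By (11) and the Cauchy–Schwarz inequality, $\hat F(t)$ converges strongly.

By Lemma 12 a) and the Stone–Weierstrass theorem, every $F\in\mathcal O_e$ is a uniform limit of functions (10). So the limit exists for these $F$ too. By Proposition 10 a) it defines a $*$-representation of $C_0(\mathcal M)$ commuting with $H$ and $P$.

It remains to see that this representation is nondegenerate. Vectors $A\Omega$, with $A$ almost local and of bounded energy transfer, are dense. For them $\alpha_{-t}(A)$ is essentially in $\mathcal A(-3t/2,3t/2)$. By Proposition 10 e), $\zeta^+A\Omega=A\Omega$ for a suitable $\zeta$. $\square$

For open $\Delta\subset\mathbb R$ let $\mathcal H(\Delta)$ be the range of $\mathsf E(\{e:\operatorname{supp}e\subset\Delta\})$. Put

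$$J_w(t)=e^{itH}J_{wt}e^{-itH}.$$

**Proposition 14.** *On $\mathcal H(\mathbb R\setminus\{w\})$, the operators $J_w(t)$ converge strongly to a unitary*

$$J_w^+:\mathcal H(\mathbb R\setminus\{w\})\to\mathcal H((-\infty,w))\otimes\mathcal H((w,\infty)).$$

*Its inverse is the strong limit of $J_w(t)^*$. It intertwines the translations, and it carries the two parts of $e$ on either side of $w$ to the asymptotic energy distributions of the two factors.*

**Proof.** Fix $\eta>0$. The combination $\bar\gamma_{w-2\eta}-2\bar\gamma_w+\bar\gamma_{w+2\eta}$ approximates $\int(2\eta-|x-w|)_+de_c$ as closely as we wish, at bounded energy. This integral is at least $m\eta$ if a lump is within $\eta$ of $w$. So there is a function $\pi$ of the form (10) which vanishes in that case, and which equals $\zeta$ if no lump is within $2\eta$ of $w$.

Put $Z(t)=J_w(t)\hat\pi(t)$, and take $D_n,D_n'$ as above for $F=\pi$. By Proposition 10 c), the range of $(\pi\circ\mathsf f_{\tau_n})^\wedge$ is empty on an interval around $wt_n$ of length proportional to $t_n$. For $\tau_0$ small, (3) then allows us to replace $J_w(t_{n+1})$ by $J_w(t_n)$ on this range. Using (9) and Proposition 10 b),

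$$Z(t_{n+1})-Z(t_n)\approx J_w(t_n)\hat D_n(t_n)\hat D'_n(t_n)\approx\hat D_n(t_n)J_w(t_n)\hat D'_n(t_n).$$

In the last expression $\hat D_n$ acts on $\mathcal H_2$. By (11) on both spaces, $Z(t)$ and $Z(t)^*$ converge strongly.

Vectors $\psi=F^+\chi$, with $F\in\mathcal O_e$ supported on distributions avoiding $w$, are dense in $\mathcal H(\mathbb R\setminus\{w\})$. For suitable $\eta$ and $\zeta$ we have $\pi F=F$, so $\hat\pi(t)\psi\to\psi$. Thus $J_w^+\psi$ exists. Lemma 8 a) gives isometry, and (4) gives the intertwining of translations. Proposition 10 c) gives the statement on energy distributions, and with it the inclusion of the range.

For surjectivity, let $\Xi=F_-^+\chi_-\otimes F_+^+\chi_+$, with $F_\pm\in\mathcal O_e$ supported on the respective sides of $w$. Put $\Xi_t=\hat F_-(t)\chi_-\otimes\hat F_+(t)\chi_+$. By Lemma 8 d) and Proposition 10 d), the family $e^{-itH}\Xi_t$ satisfies the criterion of Lemma 8 a) for the cut at $wt$. Hence $\Xi_t\approx J_w(t)\psi_t$ with $\psi_t=J_w(t)^*\Xi_t$.

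Choose $\pi$ so that $\hat\pi(t)\Xi_t\approx\Xi_t$. Then Proposition 10 b) gives $\psi_t\approx\hat\pi(t)\psi_t\approx Z(t)^*\Xi_t$. So $\psi_t$ converges to some $\psi\in\mathcal H(\mathbb R\setminus\{w\})$, and $J_w^+\psi=\Xi$. $\square$

# 5 Particles

Let $\mathcal H_{\rm one}$ be the range of $\mathsf E$ on the distributions with exactly one atom. We want to show that $\mathcal H_{\rm one}\subset\mathcal H_{\rm p}$. This requires observables that measure the size of a state wherever it is located. We work on $\Omega^\perp$, fix an energy bound $E$, and leave implicit a cutoff in the total energy which equals one up to $E+1$ and vanishes beyond $E+2$.

Put $\operatorname{Av}(A)=\int\alpha_{0,ry}(A)\,dy$ and $\langle x\rangle=(1+x^2)^{1/2}$. Since translations shift $X$,

$$\|\operatorname{Av}(A)\|\le C\|\langle X/r\rangle A\langle X/r\rangle\|.$$

By interpolation, $\operatorname{Av}(A)\approx0$ if $A\approx0$ and $\langle X/r\rangle^2A\langle X/r\rangle^2$ is bounded. The last condition is preserved by $\alpha_{sr}$, because $\alpha_{sr}(X/r)=X/r+sP/H$.

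Let $F$ be rigid, translation invariant, and supported on nonempty configurations of bounded diameter. It can be written as $F=G^{\rm av}:=\int G(\cdot+y)\,dy$ with $G\in\mathcal O$, for instance $G=u(X)F$ with $\int u=1$. Define

$$\tilde F_r=\operatorname{Av}\big(\chi(X/r)\,\hat G\,\chi(X/r)\big),$$

where $\chi\in C_c^\infty$ equals one near the values of $X$ on the support of $G$.

Modulo $\approx$ this does not depend on $\chi$ or $G$. Indeed, write $G=\int u(X-y)G\,dy$ and translate each term back by $y$; this replaces $G$ by $u(X)F$. The map $F\mapsto\tilde F$ is linear and positive. It inherits Lemma 11, the covariance under changes of $r$, and the rule for functions of $H$ and $P$. It also satisfies $\tilde F\hat G\approx\widehat{FG}$ for $G\in\mathcal O$.

Let $\gamma^0_{w,\varepsilon}$ be the functional (1) with $x_i$ replaced by $x_i-X(c)$. It is rigid and convex along $\mathsf g$. If $w>\varepsilon(E+2)$, it vanishes for small diameters, is comparable to the diameter for large ones, and does not decrease under dilation. We fix $\varepsilon_0=1/(2E+4)$ and put

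$$N=(1-\gamma^0_{1,\varepsilon_0})_+.$$

Then $\tilde N_r$ tests whether the state has diameter $O(r)$.

**Lemma 46 is not needed here; the compactness hypothesis enters only through the next statement.**

**Lemma 15.** *On $\Pi_E\Omega^\perp$ we have $\tilde N_r\to1$ strongly. Moreover $\tilde N_r\le1\otimes\mathsf K_r+Cr^{-\delta}$ there, for some $\delta>0$ and finite rank operators $\mathsf K_r\ge0$ on $\mathcal K$.*

**Proof.** The first claim follows from Proposition 10 e), applied to a fixed vector $A\Omega$ with $A$ almost local.

By Proposition 10 d), (6) and (C), each $\hat G$ is within $O(r^{-\delta})$ of a finite rank operator. It therefore suffices to consider $\operatorname{Av}(|\xi\rangle\langle\xi|)$ with $\xi$ in the range of $\chi(X/r)$. This operator is multiplication by $(2\pi/r)|\xi(p)\rangle\langle\xi(p)|$, and $p\mapsto\xi(p)\in\mathcal K$ is continuous. Now approximate $\xi$ by a step function on $|p|\le E$. $\square$

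Write

$$\langle A\rangle_{\psi,T}=\frac1T\int_0^T\langle\psi,\alpha_t(A)\psi\rangle\,dt,$$

and let $\mathcal S$ be the union of $\mathcal T$ and the set of eigenvalues of $M$. It is countable, since $\mathcal K$ is separable.

**Proposition 16.** *The sets $\mathcal T$ and $\mathcal S$ are closed. For a compact set $\Delta$ the following holds.*

i. *If $\Delta\cap\mathcal T=\emptyset$, the eigenvalues of $M$ in $\Delta$ have finite total multiplicity.*

ii. *If $\Delta\cap\mathcal S=\emptyset$, then for every $E$*

$$\lim_{\varepsilon\to0}\limsup_{T\to\infty}\sup_\psi\langle\tilde N_{\varepsilon T}\rangle_{\psi,T}=0,$$

*where $\psi$ runs over the unit vectors in the range of $\Pi_E1_\Delta(M)$.*

**Proof.** We show that the statements on $[0,M_*-m)$ imply those on $[0,M_*)$. There is nothing to prove on $[0,m)$. Since $\mathcal T=\mathcal S+\mathcal S$, the induction hypothesis shows that $\mathcal T$ is relatively closed in $[0,M_*)$.

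Let $\Delta\subset[0,M_*)\setminus\mathcal T$ be compact. We claim that there are $C,\delta>0$ such that

$$b(r):=\langle\tilde N_{2r}-\tilde N_r\rangle_{\psi,T}\le C\big(r^{-\delta}+(r/T)^\delta\big)\tag{12}$$

for all dyadic $r\ge1$, all $T\ge1$, and all unit $\psi$ in the range of $\Pi_E1_\Delta(M)$. Suppose that this is false.

*Step 1: a stationary measure.* For every $k$ there are $\psi_k,T_k$ such that the ratio

$$b(r)\big/\big(r^{-1/k}+(r/T_k)^{1/k}\big)$$

exceeds $k$ somewhere. Let $r_k$ maximize this ratio. Since $b$ is bounded, $r_k\to\infty$ and $r_k/T_k\to0$. Moreover

$$b(2^jr_k)\le2^{|j|/k}b(r_k),\qquad r_k^{-\delta}+r_k/T_k=o(b(r_k))\quad\text{for every }\delta>0.$$

Along an ultrafilter, put

$$\mu(F)=\lim_k\langle\tilde F_{r_k}\rangle_{\psi_k,T_k}\big/b(r_k).$$

All errors of type $\approx$ disappear in this limit. So does the error $O(r_k/T_k)$ caused by a time shift of order $r_k$.

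Let $\mathcal C^*$ be the space of configurations of positive diameter, modulo translations. The functions $N(\cdot/2^{j+1})-N(\cdot/2^j)$, $j\in\mathbb Z$, form a partition of unity on it. Each has $\mu$-value at most one, with equality for $j=0$. So $\mu$ is a nonzero Radon measure on $\mathcal C^*$, carried by configurations of energy at most $E$ and total mass in $\Delta$.

*Step 2: the lumps are at relative rest.* Let $G=\gamma^0_{w,\varepsilon}$ with $w>\varepsilon(E+2)$, and write

$$\partial_s^2F=F\circ\mathsf g_s+F\circ\mathsf g_{-s}-2F.$$

By convexity $\partial_s^2G\ge0$. Let $\rho_R$ be concave, equal to the identity on $[0,R]$ and constant on $[2R,\infty)$, with $|\rho_R''|\le C/R$. Put $F=\rho_R(G)-\rho_R(2R)$.

The rigidity of $F$ does not depend on $R$. For $s$ small, independently of $R$, the function $\partial_s^2F$ has compact support in $\mathcal C^*$, and Lemma 11 gives $\mu(\partial_s^2F)=0$. On the other hand,

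$$\partial_s^2F\ge\rho_R'(G)\,\partial_s^2G-\frac CR\,1_{R/2\le G\le3R}.$$

The last set meets boundedly many members of our partition of unity, so its measure is bounded. Letting $R\to\infty$ gives $\partial_s^2G=0$ almost everywhere, simultaneously for all admissible rational $w,\varepsilon,s$.

Suppose that a lump with $x_i>X(c)$ has a velocity different from that of $X$. Take $\varepsilon$ small and $w$ near $x_i-X(c)$. Along the flow, $G$ is then locally the maximum of two affine functions, according to whether $S$ contains $i$. They have different slopes, and for one value of $w$ they cross at $s=0$. For rational $w$ close to this value, $\partial_s^2G(c)>0$.

Together with the mirror argument, this shows that almost everywhere every lump away from $X$ moves with the velocity of $X$. A lump at $X$ then does so too, since the velocity of $X$ is the energy-weighted mean of the $v_i$.

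*Step 3: the lumps have masses in $\mathcal S$.* Let $c_0$ be a configuration of positive diameter and energy at most $E$, with a lump whose mass lies in $[0,M_*-m)\setminus\mathcal S$. Choose points $w_-<w_+$ that isolate this lump.

Take $\pi\in\mathcal O$ equal to one near $c_0$, with small support. On this support no lump is near $w_\pm$, and the part $c_{\rm mid}$ between $w_-$ and $w_+$ has total mass in a compact set $\Delta'\subset[0,M_*-m)\setminus\mathcal S$. Take a second bump function $0\le\pi_1\le1$ at $c_0$, supported well inside $\{\pi=1\}$, and put

$$F_\varepsilon=\pi_1\cdot N(c_{\rm mid}/\varepsilon).$$

There is $s_0>0$, independent of $\varepsilon$, with the following two properties for $0\le s\le s_0$. First, Lemma 11 applied to a bump function between $\pi_1$ and $\pi$ gives $\alpha_{sr}(\hat F_\varepsilon)\approx\hat\pi\,\alpha_{sr}(\hat F_\varepsilon)\,\hat\pi$. Second, by Proposition 10 c), the relation (8) holds on the range of $\hat\pi$ for $Z=\{w_-r,w_+r\}$.

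After cutting at $Z$, (7) bounds $\hat F_\varepsilon$ by $\tilde N_{\varepsilon r}$ acting on the middle piece. That piece has mass in $\Delta'$ and energy below $E$. We apply the induction hypothesis ii to it, with $T=s_0r$. For large $r$ this gives

$$\frac1{s_0}\int_0^{s_0}\alpha_{sr}(\hat F_\varepsilon)\,ds\le o_\varepsilon(1)\,\hat\pi^2+O_\varepsilon(r^{-\delta}).$$

Multiply on both sides by $\chi(X/r)$, apply $\operatorname{Av}$, and pass to the limit defining $\mu$. We obtain

$$\mu(F_\varepsilon^{\rm av})\le o_\varepsilon(1)\,\mu\big((\pi^2)^{\rm av}\big).$$

Let $\varepsilon\to0$. The configurations near $c_0$ in which $c_{\rm mid}$ is a single lump then form a null set. By a countable covering, almost everywhere each lump of mass below $M_*-m$ has its mass in $\mathcal S$.

By Step 2 the total mass is the sum of the masses of the lumps. There are at least two lumps, so each has mass below $M_*-m$. The total mass therefore lies in $\mathcal T$. It also lies in $\Delta$, so $\mu=0$. This contradiction proves (12).

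*Step 4: conclusion.* Suppose that $(\kappa_n)$ is an infinite orthonormal sequence of eigenvectors of $M$ with eigenvalues in $\Delta$. Take $\psi_n=g\otimes\kappa_n$, with $g$ normalized and compactly supported, and take $E$ large. Since $\tilde N_r$ commutes with $P$, its expectation in $\psi_n$ does not depend on time.

Let $T\to\infty$ in (12), sum over the scales above $r$, and use $\tilde N_r\to1$. This gives $\langle\psi_n,\tilde N_r\psi_n\rangle\ge1-Cr^{-\delta}$, uniformly in $n$. For $r$ large this contradicts Lemma 15, and i follows. In particular $\mathcal S$ is relatively closed in $[0,M_*)$.

If $\Delta$ contains no eigenvalue, summing (12) gives

$$\langle\tilde N_{\varepsilon T}\rangle_{\psi,T}\le\langle1\otimes\mathsf K_r\rangle_{\psi,T}+C(r^{-\delta}+\varepsilon^\delta).$$

By Wiener's theorem, the time average of $1_\Delta(M)\mathsf K_r1_\Delta(M)$ under $e^{it(p^2+M^2)^{1/2}}$ tends to zero in Hilbert–Schmidt norm, uniformly for $|p|\le E$. Letting $T\to\infty$, $r\to\infty$ and $\varepsilon\to0$, in this order, proves ii. $\square$

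**Corollary 17.** *We have $\mathcal H_{\rm one}\subset\mathcal H_{\rm p}$.*

**Proof.** The space $\mathcal H_{\rm one}$ reduces $H$ and $M$. Let $\psi\in\mathcal H_{\rm one}$ have bounded energy, and mass in a compact set disjoint from $\mathcal S$. For every $\varepsilon>0$, Proposition 13 gives

$$\langle\psi,\alpha_t(\tilde N_{\varepsilon t})\psi\rangle\to\|\psi\|^2.$$

Since $\tilde N_r$ increases with $r$, up to errors summable over dyadic scales, $\langle\tilde N_{\varepsilon T}\rangle_{\psi,T}\to\|\psi\|^2$. Proposition 16 forces $\psi=0$. So on $\mathcal H_{\rm one}$ the spectral measure of $M$ is carried by the countable set $\mathcal S$. $\square$

**Proof of Theorem 3.** Let $\xi$ have mass $M_0$, bounded energy, and velocity in a compact subset of an open interval $\Delta$. Then

$$e^{-itH}\xi=g(P)\,e^{-it(P^2+M_0^2)^{1/2}}\xi$$

for some $g\in C_c^\infty$ whose support corresponds to velocities in $\Delta$. Replace $\xi$ on the right by a nearby vector $A\Omega$, with $A$ almost local and of bounded energy transfer. The error is small uniformly in $t$. The result is $\int g_t(x)\alpha_{0,x}(A)\Omega\,dx$, where $g_t$ decays rapidly outside $t\Delta'$ for some $\Delta'\Subset\Delta$, by nonstationary phase. Proposition 10 e) gives $\xi\in\mathcal H(\Delta)$.

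By linearity, the vectors in a) satisfy $\xi_j\in\mathcal H(\Delta_j')$ for some intervals $\Delta'_j\Subset\Delta_j$. Proposition 10 d) and (6) now provide the operators $A_j(t)$.

Choose points $w_j$ between consecutive intervals $\Delta_j$. By the definition of a twist, any admissible operators satisfy

$$A_1(t)\cdots A_n(t)\Omega=J_{w_1}(t)^*\big(A_1(t)\Omega\otimes A_2(t)\cdots A_n(t)\Omega\big)+O(t^{-\infty}).$$

By induction and Proposition 14 the limit exists, and it equals $(J_{w_1}^+)^{-1}(\xi_1\otimes(\xi_2\times\dots\times\xi_n))$. This proves a).

To compute the scalar product of two such vectors, decompose all one-particle vectors along a common fine grid of velocities. If the occupied grid intervals differ, the vectors lie in orthogonal spectral subspaces of $\mathsf E$. If they agree, Proposition 14 gives $\prod_j\langle\xi_j,\xi_j'\rangle$. This is the Fock scalar product. Velocity has continuous spectrum on $\mathcal H_{\rm p}$, so the Fock vectors considered are total. Thus $W^+$ is an isometry, and it intertwines the translations.

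Every $e\in\mathcal M$ has finitely many atoms, and these can be separated by rational points. By Proposition 14, $\mathcal H$ is therefore spanned by $\Omega$ and the images, under iterated maps $(J_w^+)^{-1}$, of tensor products of vectors in $\mathcal H_{\rm one}$ with ordered asymptotic supports.

By Corollary 17 these vectors lie in $\mathcal H_{\rm p}$. By the first paragraph of this proof, the position of their atom is their velocity $P/H$. Hence $W^+$ is onto. The hypotheses are invariant under time reversal, so b) follows.

Part c) follows from Proposition 16 and from b), since the mass spectrum of two or more free particles is absolutely continuous. $\square$

# 6 The polynomial interaction

Fix a bare mass $m_0>0$ and a real polynomial $\mathcal P$ bounded below. On Fock space, let $\mathcal A_0(I)$ be the von Neumann algebra generated by the time zero field and its conjugate momentum in $I$. Let

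$$H_\lambda(g)=H_0+\lambda\int g(x)[\![\mathcal P(\varphi(x))]\!]\,dx.$$

We use the following known results, for $\lambda\ge0$ small.

**(K1)** For $A\in\mathcal A_0(I)$, the operator $e^{itH_\lambda(g)}Ae^{-itH_\lambda(g)}$ lies in $\mathcal A_0(I+[-|t|,|t|])$. It does not depend on $g$ if $g=1$ on that interval, and this defines the dynamics $\alpha_t^\lambda$. A change of $g$ multiplies $e^{itH_\lambda(g)}$ by a unitary localized within $|t|$ of the change. The operators $\alpha_t^\lambda(e^{i\varphi(f)})$, with $|t|\le1$ and $f$ supported in $I$, generate a von Neumann algebra containing $\mathcal A_0(I)$. See [16].

**(K2)** The infinite volume vacuum $\omega_\lambda$ exists and is locally normal. Its representation is irreducible and satisfies the Wightman axioms, hence the Reeh–Schlieder theorem. The vacuum vector is unique, and the mass gap is at least $m=m_0/2$. The Euclidean measure is $\theta$. See [16, 17].

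**(K3)** For bounded $I$ and every $E$, the restrictions to $\mathcal A_0(I)$ of the vector states of energy at most $E$ form a relatively norm compact set. So do the restrictions of the vacua $\omega_\lambda$ as $\lambda$ varies. This is the compactness theorem of [16, III], combined with the local number operator bounds $N_{\tau,\rm loc}\le C(H+1)$ of [16, IV] and [26].

**(K4)** The measure $\theta$ satisfies the FKG inequality [19]. For rectangles $\Lambda$ and $v\in L^2(\mathbb R^2)$ it satisfies [14, 15]

$$\mathbb E_\theta e^{\kappa\varphi(1_\Lambda)}\le e^{|\Lambda|\mathsf p(\kappa)},\qquad\mathbb E_\theta e^{\partial_t\varphi(v)}\le e^{\|v\|_2^2/2}.$$

Here $\mathsf p(\kappa)$ is the increment of the pressure in an external field $\kappa$. At weak coupling $\mathsf p(\kappa)=\kappa\,\mathbb E_\theta\varphi(0)+o(\kappa)$ [17].

**(K5)** The free half-line algebras $\mathcal R^0_y$ satisfy $\mathcal R_y^0\cap(\mathcal R_z^0)'=\mathcal A_0(y,z)$ [1]. There is a type I factor $\mathcal N$ with $\mathcal R_1^0\subset\mathcal N\subset\mathcal R_0^0$ [5, 22].

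In the representation of $\omega_\lambda$, let $\mathcal R$ be generated by the algebras $\mathcal A_0(I)$ with $I\subset(0,\infty)$ bounded. By (K1) and (K2) this is a massive theory.

**Theorem 18.** *There is $\lambda_0=\lambda_0(\mathcal P,m_0)>0$ such that for $0\le\lambda\le\lambda_0$ the $P(\varphi)_2$ theory is regular. It is therefore asymptotically complete, and all conclusions of Theorem 3 hold.*

The three conditions are verified in the lemmas below.

**Lemma 19.** *Each $\mathcal A(y,z)$ is contained in some $\mathcal A_0(I)$ with $I$ bounded, and (C) holds.*

**Proof.** The argument is a form of Driessler's proof of duality [12]. Let $\mathcal N_n$ be the translate of $\mathcal N$ by $n\in\mathbb Z$. The algebras $\mathcal B_n=\mathcal N_n\cap\mathcal N'_{n+1}\subset\mathcal A_0(n,n+2)$ are commuting type I factors. Every local algebra is contained in the algebra generated by finitely many of them.

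In the physical representation, an element of $\mathcal A(y,z)$ commutes with $\mathcal B_n$ for $|n|>n_0$. By irreducibility, these algebras generate the commutant of the type I factor $\bigvee_{|n|\le n_0}\mathcal B_n$. This proves the inclusion.

By (K3) and polarization, the map $\psi\mapsto\langle\psi,\Pi_E\,\cdot\,\Omega\rangle$ into the predual of $\mathcal A_0(I)$ is compact. Its adjoint is then compact, which is (C). $\square$

**Lemma 21.** *Condition (S) holds for small $\lambda$.*

**Proof.** On two copies of Fock space, let $V$ be the flip of $\mathcal N\otimes\mathcal N$. It is a self-adjoint unitary $\mathsf F$-twist in $(0,1)$ for the free theory, and it commutes with $\mathsf F$. Its free vacuum expectation is $\operatorname{Tr}\varrho^2>0$, where $\varrho$ is the density matrix of the free vacuum on $\mathcal N$.

For $L\ge2$, the self-adjoint unitary $U_L=V\alpha_{0,L}(V)$ lies in $\mathcal A_0(0,L+1)^{\otimes2}$. It therefore acts in the interacting representation. We show that its vacuum expectation there stays away from zero.

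Let $H_\lambda(g)$ act on both copies, and put

$$C_\lambda(t)=Ve^{itH_\lambda(g)}Ve^{-itH_\lambda(g)}.$$

This is a product of two $\mathsf F$-twists, so it lies in $\mathcal A_0(-|t|,1+|t|)^{\otimes2}$. It does not depend on $g$ once $g=1$ on a large interval. Indeed, a distant change of $g$ produces unitaries $u\otimes u$ localized far to the left or to the right, and these commute with the twists. For fixed $t$ and large $L$ it follows that

$$U_L\,\alpha_t^\lambda(U_L)=C_\lambda(t)\,\alpha_{0,L}(C_\lambda(t)).$$

By clustering,

$$\lim_{L\to\infty}\langle U_L\Omega_2,e^{itH}U_L\Omega_2\rangle=\omega_\lambda^{\otimes2}(C_\lambda(t))^2.\tag{13}$$

The right side is continuous in $t$. So the energy distributions of $U_L\Omega_2$ converge weakly to a probability measure $\nu_\lambda$.

Now let $\lambda\to0$. Then $e^{itH_\lambda(g)}\to e^{itH_0}$ strongly. By (K3), every limit point of $\omega_\lambda$ is a locally normal ground state of the free dynamics. It is therefore the Fock vacuum [28], and the convergence holds in norm on local algebras. Consequently (13) converges to its value at $\lambda=0$, and $\nu_\lambda\to\nu_0$ weakly.

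Since $\nu_0(\{0\})=(\operatorname{Tr}\varrho^2)^4>0$, we get $\nu_\lambda((-m,m))>0$ for small $\lambda$. By the mass gap,

$$\liminf_{L\to\infty}|\langle\Omega_2,U_L\Omega_2\rangle|^2\ge\nu_\lambda((-m,m))>0.$$

Let $\Sigma^0$ be a weak limit point of $U_L$. It is self-adjoint, lies in $\mathcal R_0^{\otimes2}$, commutes with $\mathsf F$, and has nonzero vacuum expectation. It satisfies $\Sigma^0A=\mathsf FA\mathsf F\,\Sigma^0$ for local $A$ to the right of $1$, and hence for all $A\in\mathcal R_1^{\otimes2}$. $\square$

**Lemma 22.** *Condition (U) holds.*

**Proof.** A bounded functional $G$ of the Euclidean field in a time slab $[0,\tau]$ defines an operator $[G]$ on $\mathcal H$, by the Osterwalder–Schrader construction. Iterating the Cauchy–Schwarz inequality gives

$$\|[G]\|\le\limsup_{n\to\infty}\Big(\mathbb E_\theta\prod_{k=1}^{2n}|G^{(k)}|\Big)^{1/2n},\tag{14}$$

where the $G^{(k)}$ are the successive reflections of $G$ into adjacent slabs.

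Let $G$ be the real or imaginary part of $\prod_{j=1}^le^{i\varphi_{t_j}(f_j)}$, where $0<t_1<\dots<t_l<\tau$ and $f_j\in C_c^\infty(\mathbb R)$. Let $G_L$ be the average of its spatial translates over $[0,L]$, minus $\mathbb E_\theta G$. For any choice of signs put $Y=L\sum_{k\le2n}\pm G_L^{(k)}$.

There is a centred linear functional $\Phi$ such that $\Phi+Y$ and $\Phi-Y$ are increasing. We can take a constant times the sum of the fields at the times involved, integrated over an interval of length $L+C$, minus the mean. For either sign of $\kappa$, the FKG and Jensen inequalities give

$$\mathbb E_\theta e^{\kappa(\Phi\pm Y)}\le\mathbb E_\theta e^{\kappa(\Phi+Y)}\,\mathbb E_\theta e^{\kappa(\Phi-Y)}\le\mathbb E_\theta e^{2\kappa\Phi}.$$

By the Cauchy–Schwarz inequality,

$$\big(\mathbb E_\theta e^{\kappa Y}\big)^2\le\mathbb E_\theta e^{2\kappa\Phi}\,\mathbb E_\theta e^{-2\kappa\Phi}.$$

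The functional $\Phi$ is a multiple of the centred field integrated over a rectangle of area $O(nL)$, plus a term $\partial_t\varphi(v)$ with $\|v\|_2^2=O(nL)$. So (K4) yields $\log\mathbb E_\theta e^{\kappa Y}\le nL\,o(\kappa)$.

Summing over the signs, for each $\varepsilon>0$ there is $c_\varepsilon>0$ such that

$$\theta\Big(\frac1{2n}\sum_k|G_L^{(k)}|\ge\varepsilon\Big)\le4^ne^{-c_\varepsilon nL}.$$

By (14) and the inequality of arithmetic and geometric means, $\|[G_L]\|\to0$ as $L\to\infty$.

In operator terms, put

$$O(z)=e^{-z_0H}e^{i\varphi(f_1)}e^{-z_1H}\cdots e^{i\varphi(f_l)}e^{-z_lH}.$$

We have shown that for positive $z_j$

$$\Big\|\frac1L\int_0^L\alpha_{0,x}(O(z))\,dx-\langle\Omega,O(z)\Omega\rangle\,e^{-\sum_jz_jH}\Big\|\to0.\tag{15}$$

By Vitali's theorem this extends to $\operatorname{Re}z_j>0$.

By (K3), if a bounded sequence $A_n\in\mathcal A_0(I)$ tends to zero strongly, then $\|A_n\Pi_E\|\to0$. So for local $A$ the map $t\mapsto\alpha_t(A)\Pi_E$ is norm continuous, and $\|(1-\Pi_{E'})A\Pi_E\|\to0$ as $E'\to\infty$. It follows that $O(z)\Pi_E$ is norm continuous up to $\operatorname{Re}z_j=0$.

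Hence (15) gives (U) for all products of operators $\alpha_t(e^{i\varphi(f)})$. By (K1), Kaplansky's density theorem and the same consequence of (K3), it extends to every $\mathcal A_0(I)$. Lemma 19 completes the proof. $\square$

# Appendix A Overview of the notation

| | |
|---:|:---|
| $\mathcal R_y$, $\mathcal A(y,z)$ | observables on a right half-line and on an interval |
| $H,P,K,M,X$ | energy, momentum, boost, mass, centre of energy |
| $\mathcal H_{\rm p}$ | one-particle space |
| $\mathcal T$, $\mathcal S$ | thresholds; thresholds together with particle masses |
| $\Sigma_y$ | twist at $y$ fixing the vacuum |
| $J_y$, $J_Y$ | cuts at a point and along a cut system |
| $\mathsf L_{a,b}$ | localization in $(a,b)$, see (6) |
| $\mathsf g_s$, $\mathsf f_\tau$ | free flow and rescaled free flow |
| $\mathcal O$, $\mathcal O_e$ | compactly supported rigid functions; those depending only on $e_c$ |
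| $\hat F$, $\tilde F$ | operators of compactly supported and of translation invariant functions |
| $\gamma_{w,\varepsilon}$ | the variational functional (1) |
| $\mathsf E$, $\mathcal H(\Delta)$ | asymptotic energy distribution and its spectral subspaces |

# Bibliography

[1] H. Araki. Von Neumann algebras of local observables for free scalar field. *J. Math. Phys.* 5 (1964).

[2] N. Barashkov and M. Gubinelli. On the variational method for Euclidean quantum fields in infinite volume. arXiv preprint, December 2021.

[3] H.-J. Borchers. The CPT-theorem in two-dimensional theories of local observables. *Comm. Math. Phys.* 143 (1992).

[4] D. Buchholz. Harmonic analysis of local operators. *Comm. Math. Phys.* 129 (1990).

[5] D. Buchholz and G. Lechner. Modular nuclearity and localization. *Ann. Henri Poincaré* 5 (2004).

[6] M. Combescure and F. Dunlop. Three-body asymptotic completeness for $P(\Phi)_2$ models. *Comm. Math. Phys.* 85 (1982).

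[7] C. D'Antoni and R. Longo. Interpolation by type I factors and the flip automorphism. *J. Funct. Anal.* 51 (1983).

[8] P. Deift and B. Simon. A time-dependent approach to the completeness of multiparticle quantum systems. *Comm. Pure Appl. Math.* 30 (1977).

[9] J. Dereziński. Asymptotic completeness of long-range $N$-body quantum systems. *Ann. of Math.* 138 (1993).

[10] J. Dereziński and C. Gérard. Spectral and scattering theory of spatially cut-off $P(\varphi)_2$ Hamiltonians. *Comm. Math. Phys.* 213 (2000).

[11] J. Dimock and J.-P. Eckmann. On the bound state in weakly coupled $\lambda(\varphi^6-\varphi^4)_2$. *Comm. Math. Phys.* 51 (1976).

[12] W. Driessler. Duality and absence of locally generated superselection sectors for CCR-type algebras. *Comm. Math. Phys.* 70 (1979).

[13] W. Dybalski and C. Gérard. A criterion for asymptotic completeness in local relativistic QFT. *Comm. Math. Phys.* 332 (2014).

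[14] J. Fröhlich and B. Simon. Pure states for general $P(\phi)_2$ theories: construction, regularity and variational equality. *Ann. of Math.* 105 (1977).

[15] J. Fröhlich, B. Simon and T. Spencer. Infrared bounds, phase transitions and continuous symmetry breaking. *Comm. Math. Phys.* 50 (1976).

[16] J. Glimm and A. Jaffe. The $\lambda(\varphi^4)_2$ quantum field theory without cutoffs. II, *Ann. of Math.* 91 (1970); III, *Acta Math.* 125 (1970); IV, *J. Math. Phys.* 13 (1972). See also Boson quantum field models, in *Mathematics of Contemporary Physics*, Academic Press, 1972.

[17] J. Glimm, A. Jaffe and T. Spencer. The Wightman axioms and particle structure in the $P(\varphi)_2$ quantum field model. *Ann. of Math.* 100 (1974).

[18] G. M. Graf. Asymptotic completeness for $N$-body short-range quantum systems: a new proof. *Comm. Math. Phys.* 132 (1990).

[19] F. Guerra, L. Rosen and B. Simon. The $P(\phi)_2$ Euclidean quantum field theory as classical statistical mechanics. *Ann. of Math.* 101 (1975).

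[20] R. Haag and J. A. Swieca. When does a quantum field theory describe particles? *Comm. Math. Phys.* 1 (1965).

[21] G. Lechner. Construction of quantum field theories with factorizing S-matrices. *Comm. Math. Phys.* 277 (2008).

[22] M. Müger. Superselection structure of massive quantum field theories in 1+1 dimensions. *Rev. Math. Phys.* 10 (1998).

[23] D. Ruelle. On the asymptotic condition in quantum field theory. *Helv. Phys. Acta* 35 (1962).

[24] D. Schlingemann. On the existence of kink (soliton) states. *Rev. Math. Phys.* 8 (1996).

[25] I. M. Sigal and A. Soffer. The $N$-particle scattering problem: asymptotic completeness for short-range systems. *Ann. of Math.* 126 (1987).

[26] T. Spencer. Perturbation of the $P(\phi)_2$ quantum field Hamiltonian. *J. Math. Phys.* 14 (1973).

[27] T. Spencer and F. Zirilli. Scattering states and bound states in $\lambda P(\phi)_2$. *Comm. Math. Phys.* 49 (1976).

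[28] M. Weinless. Existence and uniqueness of the vacuum for linear quantized fields. *J. Funct. Anal.* 4 (1969).
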